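\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Z{\mathrm Z}
\def\LE{\mathrm{LE}}
\def\End{\mathrm{end}}
\def\diam{\mathrm{diam}}
\def\dist{\mathrm{dist}}
\def\cL{\mathcal L}
\def\cS{\mathcal S}

\begin{document}

\title[On the convergence of long-range LERW]{On the convergence of long-range loop-erased random walks to M\"obius covariant jump paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider random walks on $\mathbb Z^d$ whose step distribution decays as $|x|^{-d-\alpha}$ with $d/2<\alpha<\min(d,2)$, so that the limiting stable process has double points but does not hit points. We prove that their loop-erasures have a scaling limit in every bounded Lipschitz domain. The limit is a self-avoiding pure jump path, does not depend on the step distribution, and is covariant under M\"obius transformations. The proof treats the long jumps of the walk as a mass. We also adapt the comparison of massive and massless loop-erased walks made by Chelkak and Wan~\cite{CW}.
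\end{abstract}

\maketitle

\section{Introduction}
The loop-erased random walk (LERW) is obtained from a random walk by deleting its loops in the order in which they are closed. For nearest-neighbour walks, the scaling limit is known to exist in both dimensions where it is not Brownian. In the plane it is SLE(2), by Lawler, Schramm and Werner~\cite{LSW}; see~\cite{YY} for universality. In dimension three it was constructed by Kozma~\cite{Kozma} and studied further in~\cite{SS,LS}. The recent papers~\cite{Cai,CLS} characterize the three-dimensional limit through the Brownian loop soup, and~\cite{CLS} also treats inversions. Cao~\cite{Cao} constructed scaling limits on resistance spaces, where the limiting process hits points.

Much less is known for \emph{long-range} walks, which converge to an isotropic $\alpha$-stable process. This process has double points if $\alpha>d/2$ (see~\cite{Taylor}) and does not hit points if $\alpha<d$. In the regime
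\begin{equation}\label{eq:range}
d/2<\alpha<\min(d,2),\qquad d\in\{1,2,3\},
\end{equation}
it thus has loops on all scales, and there is no evident way to erase them. The simulations of Xiao, Pan, Fan and Deng~\cite{XPFD} indicate that the growth exponent of the LERW is non-trivial here and varies continuously with $\alpha$. To our knowledge, the existence of a scaling limit was open for every pair $(d,\alpha)$ in~\eqref{eq:range}. We prove it for all of them.

Let $p$ be a symmetric, strictly positive probability distribution on $\mathbb Z^d\smallsetminus\{0\}$ such that $|x|^{d+\alpha}p(x)\to c_p\in(0,\infty)$ as $|x|\to\infty$. Let $\Omega\subset\R^d$ be a bounded Lipschitz open set and let $m:\overline\Omega\to[0,\infty)$ be a continuous function, the \emph{mass}. The walk on $\delta\mathbb Z^d$ starts at $a^\delta\to a\in\Omega$ and jumps from $x$ to $y$ at rate $c_p^{-1}\delta^{-\alpha}p((y-x)/\delta)$. It is killed at rate $m(x)$, and also when it jumps out of $\Omega$. We denote by $\gamma^\delta$ the loop-erasure of the sequence of points of $\Omega$ that it visits. Put
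\[
J(x,y):=|x-y|^{-d-\alpha},\qquad \kappa(x)=\kappa^{(m)}_\Omega(x):=m(x)+\int_{\R^d\smallsetminus\Omega}J(x,y)\,dy .
\]
The distance between two finite sequences $\omega,\omega'$ is $\min\max_t|\omega_{i(t)}-\omega'_{j(t)}|$, where the minimum is over non-decreasing surjective enumerations $i,j$. A \emph{path} is an element of the completion of this pseudometric space. Convergence of paths implies Hausdorff convergence of their ranges and keeps track of the order of points. The last point of $\gamma$ is denoted by $\gamma_\End$.

\begin{theorem}\label{thm}
Assume~\eqref{eq:range}.

\smallskip\noindent (i) As $\delta\to0$, the paths $\gamma^\delta$ converge in law. The limit $\P^{(m)}_{(\Omega;a)}$ does not depend on $p$.

\smallskip\noindent (ii) Let $\varphi$ be a M\"obius transformation with no pole in $\overline\Omega$ and $m'\circ\varphi:=|\varphi'|^{-\alpha}m$. Then $\P^{(m')}_{(\varphi(\Omega);\varphi(a))}$ is the image under $\varphi$ of $w(\gamma_\End)\,\P^{(m)}_{(\Omega;a)}(d\gamma)$, where
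\begin{equation}\label{eq:w}
w(x):=|\varphi'(a)|^{\frac{\alpha-d}2}\,|\varphi'(x)|^{\frac{\alpha+d}2}\,\kappa^{(m')}_{\varphi(\Omega)}(\varphi(x))\big/\kappa^{(m)}_\Omega(x).
\end{equation}
In particular, the massless limit conditioned on its endpoint is M\"obius invariant.

\smallskip\noindent (iii) The limit is a self-avoiding pure jump path, in the following sense. For each $\varepsilon>0$, the probabilities of the two events below vanish as $\delta\to0$ and then $r\to0$:
\begin{itemize}
\item some subpath of $\gamma^\delta$ of diameter greater than $\varepsilon$ has no jump longer than $r$;
\item two points of $\gamma^\delta$, between which it makes a jump longer than $\varepsilon$, are within distance $r$ of each other.
\end{itemize}

\smallskip\noindent (iv) If the walk is conditioned to jump out of $\Omega$ before being killed by the mass, then $\gamma^\delta$ converges to a law mutually absolutely continuous with $\P^{(0)}_{(\Omega;a)}$. The density is at most $\exp(c_0\|m\|_\infty\diam(\Omega)^\alpha)$, where $c_0=c_0(d,\alpha)$.
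\end{theorem}

\begin{remark}
(i) The stable process has double points, so it violates the second property in (iii). The limit is therefore not the stable process.

\smallskip\noindent (ii) We obtain no rate of convergence, and we do not discuss the growth exponent or the natural parametrization. The borderline case $d=\alpha=1$ is not covered.
\end{remark}

The density bounds behind Theorem~\ref{thm}(iv) come from the treatment of the planar massive LERW by Chelkak and Wan~\cite{CW}, which follows ideas of~\cite{MS,BBK}. There the perturbed LERW is compared with the unperturbed one through the density of the underlying walks. The effect of the killing is controlled by an expected lifetime, uniformly in the geometry. For a long-range walk, \emph{the jumps longer than $r$ act as a mass of order $r^{-\alpha}$}, so lifetimes and densities appear here too, on every scale, even when $m=0$. They enter in two ways.
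\begin{itemize}
\item The chance of escaping from an arbitrary set is comparable to a mass times a lifetime, times a factor that does not depend on the starting point. Combined with an intersection estimate for the massive LERW, this shows that two disjoint branches of the spanning forest rarely come close (Proposition~\ref{prop:two}).
\item Walks on two different lattices can be glued along their long jumps. Two glued walks that differ in one cube are far apart in total variation. However, once their motion in a ball around this cube is forgotten, their relative density is close to $1$, and this comparison passes to the loop-erasures (Proposition~\ref{prop:replace}).
\end{itemize}

The scheme of changing the lattice one cube at a time, with errors controlled by near self-intersections, is due to Kozma~\cite{Kozma}. His bound on these errors, like that of~\cite{SS}, rests on the LERW being easy to hit near all of its points. A long-range walk can enter and leave a small ball by two long jumps, and we use no such property. Instead, we compare the probability that two branches miss each other in a ball with the probability that they merge there. The other borrowed ingredients are an inequality of Lyons, Peres and Schramm~\cite{LPS} and the proof of the boundary Harnack principle by Bogdan, Kulczycki and Kwa\'snicki~\cite{BKK}, which we adapt in Lemma~\ref{lem:escape}.

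In Section~\ref{sect:prelim} we introduce the partition functions and the class of chains that we work with. Section~\ref{sect:apriori} contains the a priori estimates. In Section~\ref{sect:conv} we prove that the partition functions converge, and deduce Theorem~\ref{thm}.

\section{Preliminaries}\label{sect:prelim}

\subsection{Spanning forests and partition functions}\label{sect:Z}
Let $X$ be a Markov chain on a finite set $V$, with jump rates $q(x,y)$ and killing rates $k(x)>0$. The cemetery is denoted by $\dagger$, and the generator is
\[
Lf(x)=\sum\nolimits_y q(x,y)(f(y)-f(x))+k(x)(f(\dagger)-f(x)),
\]
with $f(\dagger)=0$ unless stated otherwise. Let $G_A$ be the Green function of the chain killed on $A\subset V$. For $B\subset V\smallsetminus A$ put $F_A(B):=\det(G_A(x,y))_{x,y\in B}$, and write $F:=F_\emptyset$. For a self-avoiding path $\omega$, let $q(\omega)$ be the product of the rates of its steps. The following identities are classical (see~\cite{Lawler}):
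\begin{gather}
F(A\cup B)=F(A)F_A(B),\qquad \sum_{\omega:x\to y,\ \omega\cap A=\emptyset}q(\omega)F_A(\omega)=G_A(x,y),\label{eq:F}\\
\P_x[\,X\text{ avoids }A,\ \LE(X)=\omega\,]=q(\omega)F_A(\omega)k(\omega_\End).\label{eq:LE}
\end{gather}

Wilson's algorithm~\cite{Wilson} produces a random spanning forest of $V$ oriented towards $\dagger$. The \emph{branch} of $y$ has the law of $\LE(X)$ under $\P_y$, and its last point in $V$ is the \emph{root} of $y$. The branches of $y_1,\dots,y_N$ are a function of $N$ independent trajectories of the chain. For $f_i:V\to\R$ we define the \emph{partition function}
\begin{equation}\label{eq:Z}
\Z(y_1,\dots,y_N;f_1,\dots,f_N):=\sum_{\omega^1,\dots,\omega^N}F\bigl({\textstyle\bigcup_i}\omega^i\bigr)\prod_i q(\omega^i)\,(kf_i)(\omega^i_\End),
\end{equation}
where the sum is over disjoint self-avoiding paths $\omega^i$ started at $y_i$. This is the expectation of $\prod_if_i(\text{root of }y_i)$ on the event that the $N$ branches are disjoint.

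Suppose that $f_i\ge0$ and $\sum_if_i\le1$. We then split $\dagger$ into $\dagger_0,\dots,\dagger_N$, and send the chain dying at $x$ to $\dagger_i$, $i\geq1$, with probability $f_i(x)$. With this convention,
\begin{equation}\label{eq:labels}
\Z=\P[\,\text{the branch of }y_i\text{ ends at }\dagger_i\text{ for each }i=1,\dots,N\,].
\end{equation}

We also use the finite measure $\Pi_x:=\sum_yq(x,y)\P_y+k(x)\P_\dagger$, which describes a trajectory $Y$ just after a jump from $x$. Suppose that $\LE(X)$ begins with a path $\pi$ ending at $x$. By~\eqref{eq:F} and~\eqref{eq:LE}, the rest of $\LE(X)$ has the law of $\LE(Y)$ under $\Pi_x$ conditioned on $Y$ avoiding $\pi$.

\subsection{Admissible approximations}
Let $\cL f(x):=\mathrm{p.v.}\int(f(y)-f(x))J(x,y)dy$. Let $\xi$ be the stable process with generator $\cL$, killed at rate $m$ and on leaving $\Omega$. Below, each state has a position in $\Omega$, and distinct states may share a position. We write $x\in B$ if the position of $x$ is in $B$. Two trajectories \emph{meet} if they visit a common state.

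\begin{definition}\label{def:adm}
A sequence of chains $(V_n,q_n,k_n)$ with weights $\mu_n:V_n\to[0,\infty)$ is an \emph{admissible approximation} of $(\Omega,m)$ if $\mu_n$ converges weakly on $\overline\Omega$ to the Lebesgue measure on $\Omega$, and the following holds for each compact $K\subset\Omega$, uniformly in $x,z\in K$.
\begin{enumerate}
\item[(A1)] One has $k_n(x)-\kappa(x)\to0$. For each $r>0$ one has $q_n(x,y)=(1+o(1))\mu_n(y)J(x,y)$, uniformly over $y$ with $|x-y|\ge r$.
\item[(A2)] For each $f\in C_c^\infty(\Omega)$ one has $L_nf(x)-(\cL f-mf)(x)\to0$.
\item[(A3)] There are $c,\Lambda,r_0>0$ such that, for each $r\le r_0$ and all large $n$, two independent chains started anywhere in $B(z,r)$ and stopped on leaving $B(z,\Lambda r)$ meet in this ball with probability at least $c$.
\end{enumerate}
\end{definition}

We usually drop the index $n$. The rest of this subsection uses only (A1) and (A2).

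The stable process almost surely does not leave a Lipschitz set through its boundary~\cite{Bogdan}. By quasi-left-continuity, $\xi$ therefore stays in a compact subset of $\Omega$ until it dies. The martingale problem for $\cL-m$ is well posed, also in its stopped form. Hence (A1), (A2) and the standard convergence theory~\cite[Chapter~4]{EK} give, for starting states $x_n\to x\in\Omega$,
\begin{equation}\label{eq:IP}
X\ \to\ \xi\quad\text{in law, in the Skorokhod topology on }\Omega\sqcup\{\dagger\}.
\end{equation}
The same holds for the processes stopped on leaving a ball.

\smallskip\noindent\emph{Convention.} We fix a compact set $K\subset\Omega$. The constants $c,C,\dots$ and the meaning of `small $r$' depend only on $d,\alpha,\Omega,m,K$ and on the constants in (A3) for a neighbourhood of $K$. Each estimate is claimed for fixed centres in $K$, fixed small radii, and \emph{all sufficiently large $n$}. How large $n$ must be may depend on the centres, the radii and the approximation.
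\smallskip

Let $\tau_r$ be the time at which the chain leaves $B(z,r)$ or dies. By (A1), this happens at rate at least $cr^{-\alpha}$. So $r^{-\alpha}\tau_r$ has an exponential tail, and
\begin{equation}\label{eq:life}
\E_x\tau_r\le Cr^\alpha .
\end{equation}
Let $0\le\phi_r\le1$ be a rescaled smooth cutoff that vanishes on $B(z,r)$ and equals $1$ outside $B(z,2r)$ and at $\dagger$. By (A2) and Dynkin's formula,
\begin{equation}\label{eq:dynkin}
|L\phi_r|\le Cr^{-\alpha}\ \text{ in }B(z,2r),\qquad \P_x[\tau_{2r}\le t]\le Ctr^{-\alpha}\ \text{ for }x\in B(z,r).
\end{equation}
Next, for $x$ in a fixed neighbourhood of $z$ and for small $t\geq r$,
\begin{equation}\label{eq:hit}
\begin{aligned}
\P_x[X\text{ hits }B(z,r)]&\le C(r/|x-z|)^{d-\alpha},\\
\P_x[X\text{ hits }B(z,r)\text{ after }\tau_t]&\le C(r/t)^{d-\alpha}.
\end{aligned}
\end{equation}
There is also a constant $\Lambda_0$ such that, for $x\in B(z,r)$ and $B(y,s)\subset B(z,4r)$,
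\begin{equation}\label{eq:hitlow}
\P_x[X\text{ hits }B(y,s)\text{ before }\tau_{\Lambda_0r}]\ge c(s/r)^{d-\alpha}.
\end{equation}

By~\eqref{eq:IP}, it is enough to check~\eqref{eq:hit} and~\eqref{eq:hitlow} for $\xi$. The upper bounds follow from the formula $G_0(x,y)=c|x-y|^{\alpha-d}$ for the Green function of the stable process in $\R^d$. For the lower bound, let $W=B(z,\Lambda_0r)$. By the resolvent identity, the Green function of $\xi$ in $W$ is at least
\[
G_0(x,y)-\sup_{v\notin W}G_0(v,y)-\|m\|_\infty\int_WG_0(x,v)G_0(v,y)\,dv .
\]
The integral is at most $C(\Lambda_0r)^\alpha G_0(x,y)$. So the whole expression is at least $\frac12G_0(x,y)$ for $x,y\in B(z,4r)$, if $\Lambda_0$ is large and $r$ is small. This gives~\eqref{eq:hitlow}.

Let $B=B(z,s)\Subset\Omega$, and let $\tau$ be the time at which a process leaves $B$ or dies. By the Ikeda--Watanabe formula~\cite{IW}, the exit position of $\xi$ has the density $P_B(x,y):=\E_x\int_0^\tau J(\xi_t,y)dt$. It is bounded by the massless kernel, which is explicit~\cite{BGR}:
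\begin{equation}\label{eq:riesz}
P_B(x,y)\le C\,(s^2-|x-z|^2)^{\alpha/2}\,(|y-z|^2-s^2)^{-\alpha/2}\,|x-y|^{-d}.
\end{equation}

\begin{lemma}\label{lem:exit}
Let $x_n\to x\in B$ and $\varepsilon>0$. Uniformly over states $y$ such that $\dist(y,B)\ge\varepsilon$, one has
\[
\P_{x_n}[X_\tau=y]=(1+o(1))\,\mu(y)P_B(x,y).
\]
The probability that $X_\tau$ is a state with $\dist(X_\tau,B)<\varepsilon$ vanishes as $n\to\infty$ and then $\varepsilon\to0$. For continuous $f_i$, the probability that $X_\tau=\dagger_i$ converges to $\E_x\int_0^\tau(\kappa f_i)(\xi_t)dt$.
\end{lemma}

\begin{proof}
One has $\P_{x_n}[X_\tau=y]=\E_{x_n}\int_0^\tau q(X_t,y)dt$, and similarly for $\dagger_i$. Apply (A1), the convergence~\eqref{eq:IP} and the exponential tail of $\tau$. The functions $J(\cdot,y)$ involved are equicontinuous on $B$, which gives the uniformity. The second claim follows from~\eqref{eq:IP} and~\eqref{eq:riesz}.
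\end{proof}

\subsection{Lattice walks and their M\"obius images}
The assumption $\alpha>d/2$ enters only through the next lemma.

\begin{lemma}\label{lem:second}
Let $z_j$ be at least $c(r/s)^d$ points of $B(z,3r)\smallsetminus B(z,2r)$ at mutual distances at least $s$. Let $T_j\subset B(z_j,s)$ be sets of states and $W=B(z,\Lambda r)$. Assume that:
\begin{itemize}
\item from $B(z,r)$, each $T_j$ is hit before leaving $W$ with probability at least $c(s/r)^{d-\alpha}$;
\item from $y\in B(z,4r)$, it is hit with probability at most $C(s/(s+|y-z_j|))^{d-\alpha}$;
\item two independent chains started in $T_j$ meet before leaving $W$ with probability at least $c$.
\end{itemize}
Then two independent chains started in $B(z,r)$ meet before leaving $W$ with probability at least $c'>0$, where $c'$ does not depend on $r$ and $s$.
\end{lemma}

\begin{proof}
Let $N$ count the sets $T_j$ hit by both chains before they leave $W$. Let $N'\le N$ count those for which the chains, restarted at the hitting times, also meet before leaving $W$. Then $\E N'\ge c(r/s)^{2\alpha-d}$. Since $2(d-\alpha)<d$,
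\[
\E N^2\le C\sum_{j,j'}\Bigl(\frac sr\cdot\frac{s}{s+|z_j-z_{j'}|}\Bigr)^{2(d-\alpha)}\le C(r/s)^{2(2\alpha-d)} .
\]
It remains to note that $\P[N'>0]\ge(\E N')^2/\E N^2$.
\end{proof}

\begin{lemma}\label{lem:lattice}
Along any sequence $\delta\to0$, the lattice walks of Theorem~\ref{thm} with $\mu\equiv\delta^d$ are admissible.
\end{lemma}

\begin{proof}
Property (A1) is the assumption on the tail of $p$. Property (A2) follows from it by Taylor's formula and the symmetry of $p$.

By the heat kernel bounds of Bass and Levin~\cite{BL}, the Green function $g$ of the walk on $\mathbb Z^d$ satisfies $g(x,y)\asymp(1+|x-y|)^{\alpha-d}$. The Green function in a set $W$ is at least $g(x,y)-\sup_{v\notin W}g(v,y)$. So, for $m=0$ and large $\Lambda$, Lemma~\ref{lem:second} applies with $s=\delta$ and one-point sets $T_j$. By~\eqref{eq:life}, the mass changes the probability in (A3) by at most $Cr^\alpha$.
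\end{proof}

Let $\varphi$ be as in Theorem~\ref{thm}(ii) and $u:=|\varphi'|^{(d-\alpha)/2}$, with $u(\dagger)=0$. We move each state $x$ of the lattice walk to $\varphi(x)$ and define
\begin{equation}\label{eq:doob}
(L'f)\circ\varphi:=|\varphi'|^{-\alpha}u^{-1}L\bigl(u\cdot(f\circ\varphi)\bigr),\qquad \mu'\circ\varphi:=\delta^d|\varphi'|^d .
\end{equation}

\begin{lemma}\label{lem:mobius}
For small $\delta$, the operators $L'$ generate an admissible approximation of $(\varphi(\Omega),m')$. Its loop-erasure from $\varphi(a^\delta)$ has the law of $\varphi(\gamma^\delta)$ weighted by $w^\delta(\gamma^\delta_\End)$, where $w^\delta\to w$ locally uniformly in $\Omega$.
\end{lemma}

\begin{proof}
The killing rate of $L'$ is $k'\circ\varphi=-|\varphi'|^{-\alpha}Lu/u$. We first check that it is positive. This is trivial if $\varphi$ is a similarity. Otherwise $u=\mathrm{const}\cdot|x-x_0|^{\alpha-d}$, where $x_0$ is the pole, and $\cL u=0$ away from $x_0$.

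Let $0<\tilde u\le u$ be smooth and equal to $u$ outside a small ball around $x_0$, so that $\cL\tilde u\le-c$ on $\overline\Omega$. Let $L^{\mathrm{full}}$ be the generator of the walk on $\delta\mathbb Z^d$ without any killing. Then $L^{\mathrm{full}}\tilde u\to\cL\tilde u$ uniformly on $\overline\Omega$, and hence
\[
-Lu(x)=-L^{\mathrm{full}}\tilde u(x)+\sum\nolimits_{y\notin\Omega}q(x,y)\tilde u(y)+m(x)u(x)>0 .
\]
This expression converges locally uniformly to $\int_{\R^d\smallsetminus\Omega}u(y)J(x,y)dy+m(x)u(x)$.

Now (A1) follows from the identity $|\varphi(x)-\varphi(y)|^2=|\varphi'(x)||\varphi'(y)||x-y|^2$ and a change of variables. Property (A2) follows from the Kelvin identity $(\cL f)\circ\varphi=|\varphi'|^{-\alpha}u^{-1}\cL(u\cdot(f\circ\varphi))$; see~\cite{BZ}.

The jump probabilities of the new chain are the old ones times $u(y)/u(x)$. The probability of dying at $x$ is multiplied by $-Lu(x)/(k(x)u(x))$. So trajectories stopped on leaving a small ball have densities bounded from below, which gives (A3). A complete trajectory ending at $x$ has the density $w^\delta(x):=-Lu(x)/(k(x)u(a^\delta))$, which converges to~\eqref{eq:w}.
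\end{proof}

\subsection{The density of the massive LERW}
The next lemma repeats an argument of~\cite[Section~2.5]{CW}. Let $\mathrm D(\gamma^\delta)$ be the density of the conditioned massive LERW of Theorem~\ref{thm}(iv) with respect to the massless one.

\begin{lemma}\label{lem:density}
Put $M:=c_0\|m\|_\infty\diam(\Omega)^\alpha$. For small $\delta$ one has $\mathrm D\le e^M$ and $\E\log\mathrm D\ge-M$, where the expectation is over the massless LERW.
\end{lemma}

\begin{proof}
Let $I$ be the integral of $m$ along the massless walk. Then $\mathrm D=\E[e^{-I}|\gamma^\delta]/\E[e^{-I}]$. The walk leaves $\Omega$ at rate at least $c_0^{-1}\diam(\Omega)^{-\alpha}$, so $\E I\le M$. Both claims follow from Jensen's inequality.
\end{proof}

\section{A priori estimates}\label{sect:apriori}
Throughout this section we work with an admissible approximation and $z\in K$.

\subsection{Meeting a massive LERW}
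We use the following result of Lyons, Peres and Schramm~\cite[Lemma~4.1 and Remark~1.3]{LPS}. Let $Y^1,Y^2$ be independent transient, possibly killed, Markov chains with the same transition probabilities. Let $\pi$ be a fixed finite sequence of states, and let $\oplus$ denote concatenation. Then
\begin{equation}\label{eq:LPS}
\P[\,Y^2\text{ meets }\LE(\pi\oplus Y^1)\,]\ \ge\ 2^{-8}\,\P[\,Y^2\text{ meets }Y^1\,].
\end{equation}

\begin{lemma}\label{lem:meet}
There is a constant $\Lambda_1$ such that the following holds for small $s$. Let $Y^1,Y^2$ be independent chains started in $B(z,s)$, and let $\tau^1,\tau^2$ be the times at which they leave $B(z,\Lambda_1s)$ or die. Then, for each $\pi$,
\[
\E\int_0^{\tau^1}\mathbf 1\bigl\{Y^2[0,\tau^2)\text{ meets }\LE(\pi\oplus Y^1[0,t])\bigr\}\,dt\ \ge\ cs^\alpha .
\]
\end{lemma}

\begin{proof}
We add a mass $\lambda s^{-\alpha}$, that is, we kill $Y^i$ at an independent exponential time $T^i$ of this rate. Let $c_*,\Lambda$ be the constants in (A3), and take $\Lambda_1\ge\Lambda$. By~\eqref{eq:life}, each chain is killed by this mass before leaving $B(z,\Lambda s)$ with probability at most $C\lambda$. Fix $\lambda$ so small that the chains killed at $T^i\wedge\tau^i$ meet with probability at least $c_*/2$.

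By~\eqref{eq:LPS}, the trajectory $Y^2[0,\tau^2)$ meets $\LE(\pi\oplus Y^1[0,T^1\wedge\tau^1))$ with probability at least $2^{-9}c_*$. By~\eqref{eq:dynkin}, $\P[\tau^1\le T^1]\le C\lambda^{-1}\Lambda_1^{-\alpha}$, which is at most $2^{-10}c_*$ for large $\Lambda_1$. So, with probability at least $2^{-10}c_*$, the meeting occurs and $T^1<\tau^1$. The claim follows since the density of $T^1$ is at most $\lambda s^{-\alpha}$.
\end{proof}

\begin{lemma}\label{lem:avoid}
There is $\beta\in(0,\alpha)$ such that the following holds for small $s$. If $\pi\subset B(z,s)$, and $Y^1,Y^2$ are started in $B(z,s)$ and run until they die, then
\[
\P[\,Y^2\text{ does not meet }\LE(\pi\oplus Y^1)\,]\le Cs^\beta .
\]
\end{lemma}

\begin{proof}
Let $U(s)$ be the supremum of this probability over $\pi$ and the starting states. Fix a small constant $s_0$, let $s<s_0$, and put $W=B(z,\Lambda_1s)$. Let $\mathcal M$ be the event that $Y^2[0,\tau^2)$ meets $\LE(\pi\oplus Y^1[0,\tau^1))$. We speak of a \emph{success} if $\mathcal M$ occurs and $Y^1$ does not visit $W$ after $\tau^1$. In this case the path $\LE(\pi\oplus Y^1[0,\tau^1))\subset W$ is never erased, so $Y^2$ meets $\LE(\pi\oplus Y^1)$.

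By~\eqref{eq:hit}, there is a constant $R_1\geq2\Lambda_1$ such that $W$ is hit from the shell $B(z,2R_1s)\smallsetminus B(z,R_1s)$ with probability at most $\frac12$. The chain jumps from $W$ into this shell at rate at least $cs^{-\alpha}$. By Lemma~\ref{lem:meet}, a success therefore has probability at least $c_1>0$.

The probability that one of the chains dies before leaving $W$ is at most $Cs^\alpha$. If this does not happen and there is no success, we \emph{restart} $Y^2$ at time $\tau^2$ and $Y^1$ at a time $\sigma$. Here $\sigma$ is the time of the return of $Y^1$ to $W$ if $\mathcal M$ occurs, and $\sigma=\tau^1$ otherwise. Let $s'$ be the least of the numbers $2^js$, $j\ge1$, such that $B(z,s')$ contains $Y^1[0,\sigma]$ and $Y^2(\tau^2)$. By the strong Markov property,
\[
U(s)\le Cs^\alpha+\E[\,U(s');\ \text{restart}\,].
\]
By (A1), \eqref{eq:life} and~\eqref{eq:hit}, one has $\P[\text{restart},\,s'\geq ts]\le Ct^{-\min(\alpha,d-\alpha)}$ for $1\le t\le s_0/s$. Also, $\P[\text{restart}]\le1-c_1$. Hence, for a small constant $\beta>0$,
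\[
\E\bigl[\,((s'\wedge s_0)/s)^\beta;\ \text{restart}\,\bigr]\le1-\tfrac12c_1 .
\]
A downward induction over the finitely many scales $2^js<s_0$ now gives $U(s)\le C_1((s\wedge s_0)/s_0)^\beta$ with a large constant $C_1\geq1$.
\end{proof}

\subsection{Escape from an arbitrary set}
Let $A\subset V$ be any set of states and $x\in A\cap B(z,r)$. Write $B_2:=B(z,2r)$. Let $\zeta$ be the first time at which $Y$ is in $A$, is outside $B_2$, or is dead. We define the \emph{lifetime}
\[
\ell(x):=1+\Pi_x[\zeta],
\]
where $\Pi_x[\,\cdot\,]$ denotes the integral and the term $1$ accounts for the jump from $x$ itself. Let $g\geq0$ be supported on the states outside $B_2$ and on $\dagger$. By the compensation formula,
\begin{equation}\label{eq:levy}
\ell(x)\min_{v\in B_2}Lg(v)\ \le\ \Pi_x[g(Y_\zeta)]\ \le\ \ell(x)\max_{v\in B_2}Lg(v).
\end{equation}
Let $h(y):=\P_y[X\text{ avoids }A]$ and $h^\circ(y):=\P_y[X\text{ avoids }A\cup B_2]$, with $h(\dagger)=1$. For a constant $R\ge4$ to be fixed, put
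\[
H:=(Rr)^\alpha\Bigl(1+\sum\nolimits_{y\notin B(z,Rr)}\mu(y)h(y)|y-z|^{-d-\alpha}\Bigr).
\]
Note that $H\le C$.

\begin{lemma}\label{lem:escape}
There is a constant $R$ such that, for small $r$ and all $A$ and $x$:

\smallskip\noindent (i) $\Pi_x[\,Y_\zeta\notin B_2\,]\le Cr^{-\alpha}\ell(x)$, where the event includes $Y_\zeta=\dagger$;

\smallskip\noindent (ii) $\Pi_x[\,Y\text{ avoids }A\,]\le Cr^{-\alpha}\ell(x)H$;

\smallskip\noindent (iii) $k(v)+\sum_{y\notin B(z,Rr)}q(v,y)h^\circ(y)\ge cr^{-\alpha}H$ for each $v\in B_2$.
\end{lemma}

\begin{proof}
(i) Since $\phi_r(x)=0$, Dynkin's formula gives
\[
\Pi_x[\phi_r(Y_\zeta)]=L\phi_r(x)+\Pi_x\Bigl[\int_0^\zeta L\phi_r(Y_t)dt\Bigr].
\]
The claim follows from~\eqref{eq:dynkin}.

\smallskip
Before proving (ii) and (iii), we show that
\begin{equation}\label{eq:sup}
\max\nolimits_{B(z,2Rr)}h\le C_2H,\qquad\text{with $C_2$ independent of $R$.}
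\end{equation}
Put $t=Rr$. The function $h$ is harmonic off $A$ and vanishes on $A$, so $Lh\ge0$ everywhere. Hence $h(v)\le\E_vh(X_{\tau_s})$ for $v\in B(z,2t)$ and $s\in[3t,4t]$. The probability of dying before leaving $B(z,s)$ is at most $Ct^\alpha$. By Lemma~\ref{lem:exit} and since $h\leq1$,
\[
h(v)\le2\sum\nolimits_{y\notin\overline{B(z,s)}}\mu(y)h(y)P_{B(z,s)}(v,y)+Ct^\alpha+o(1).
\]
For each $s$, the error term is bounded and tends to zero uniformly in $v$ and $A$. We now average over $s\in[3t,4t]$. By~\eqref{eq:riesz}, the average of $P_{B(z,s)}(v,y)$ is at most $Ct^\alpha|y-z|^{-d-\alpha}$. Since $H\ge t^\alpha$, the error term is absorbed, and~\eqref{eq:sup} follows.

\smallskip\noindent (ii) The left-hand side equals $\Pi_x[h(Y_\zeta)]$. By (i) and~\eqref{eq:sup}, the states $Y_\zeta\in B(z,2Rr)$ contribute at most $Cr^{-\alpha}\ell(x)H$. By (A1) and~\eqref{eq:levy}, the other states and $\dagger$ contribute at most $C(Rr)^{-\alpha}\ell(x)H$.

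\smallskip\noindent (iii) Define $H^\circ$ as $H$, with $h$ replaced by $h^\circ$. By (A1), the left-hand side is at least $c(Rr)^{-\alpha}H^\circ$. By~\eqref{eq:sup}, one has $h(y)-h^\circ(y)\le C_2H\,\P_y[X\text{ hits }B_2]$. We bound this probability by~\eqref{eq:hit} in a fixed neighbourhood of $z$, and by $1$ elsewhere. This gives
\[
H-H^\circ\le CH\bigl(R^{\alpha-d}+(Rr)^\alpha\bigr),
\]
with $C$ independent of $R$. If $R$ is large and $r$ is small, then $H^\circ\ge H/2$.
\end{proof}

\subsection{Two disjoint branches}
For $y_1,y_2\in V$, let $E_{z,r}(y_1,y_2)$ be the probability that the branches of $y_1$ and $y_2$ are disjoint and both visit $B(z,r)$. We say that the branches \emph{merge at} $v$ if $v$ is their first common state. The next proposition is the main estimate of the paper.

\begin{proposition}\label{prop:two}
For small $r$ and all $y_1,y_2$,
\[
E_{z,r}(y_1,y_2)\le Cr^{\beta/4}\,\P[\,\text{the branches of }y_1,y_2\text{ merge at a state of }B(z,2r)\,].
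\]
In particular, $\sum_zE_{z,r}(y_1,y_2)\le Cr^{\beta/4}$ if $z$ runs over a $cr$-separated subset of $K$.
\end{proposition}

\begin{proof}
Let $\pi^1,\pi^2$ be disjoint self-avoiding paths from $y_1,y_2$ that end at their first states $x_1,x_2$ in $B(z,r)$. Put $A:=\pi^1\cup\pi^2$ and $\ell_i:=\ell(x_i)$. Consider $(Y^1,Y^2)$ under $\Pi_{x_1}\otimes\Pi_{x_2}$, and define:
\begin{itemize}
\item $D$, the measure of the event that $Y^1$ avoids $A$ and $Y^2$ avoids $A\cup\LE(Y^1)$;
\item $D'$, the measure of the event that $Y^1$ avoids $A$ and $Y^2$ first hits $A\cup\LE(Y^1)$ at a state of $\LE(Y^1)\cap B_2$.
\end{itemize}
By Wilson's algorithm and~\eqref{eq:F},
\[
E_{z,r}=\sum_{\pi^1,\pi^2}q(\pi^1)q(\pi^2)F(A)\,D,\qquad \P[\text{merge in }B_2]\ge\sum_{\pi^1,\pi^2}q(\pi^1)q(\pi^2)F(A)\,D'.
\]
It is thus enough to show that
\begin{equation}\label{eq:DD}
D\le Cr^{-2\alpha}\ell_1\ell_2\min(H^2,r^{\beta/2}),\qquad D'\ge cr^{-2\alpha}\ell_1\ell_2H,
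\end{equation}
because $\min(H^2,r^{\beta/2})\le Hr^{\beta/4}$.

\smallskip\noindent\emph{Upper bound.} The bound with $H^2$ follows from Lemma~\ref{lem:escape}(ii). For the other one, note that both trajectories must leave $B_2$ or die before hitting $A$. By Lemma~\ref{lem:escape}(i), this has measure at most $Cr^{-\alpha}\ell_i$ for $Y^i$. By~\eqref{eq:levy}, the part on which $Y^i_\zeta$ is dead or lies outside $B(z,\sqrt r)$ has measure at most $Cr^{-\alpha/2}\ell_i$. If both exit states lie in $B(z,\sqrt r)$, we apply Lemma~\ref{lem:avoid} with $s=\sqrt r$ to the continuations. Altogether, $D\le Cr^{-2\alpha}\ell_1\ell_2(r^{\alpha/2}+r^{\beta/2})$.

\smallskip\noindent\emph{Lower bound.} The ball $B(z,r)$ contains only two states of $A$. Hence one of three fixed disjoint balls $W=B(z',\Lambda_1s)\subset B(z,r)$, with $s=cr$, does not intersect $A$. Let $T$ be the hitting time of $B(z',s)$.

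From each state of $B_2\smallsetminus B(z',s)$, the chain jumps into $B(z',s/2)$ at rate at least $cr^{-\alpha}$. Therefore $\Pi_{x_i}[T<\zeta]\ge cr^{-\alpha}(1+\Pi_{x_i}[\zeta\wedge T])$. By~\eqref{eq:life}, one also has $\Pi_{x_i}[\zeta]\le\Pi_{x_i}[\zeta\wedge T]+Cr^\alpha\Pi_{x_i}[T<\zeta]$. These two inequalities give
\[
\Pi_{x_i}[T<\zeta]\ge cr^{-\alpha}\ell_i .
\]
Assume that $T<\zeta$ for both trajectories, and consider the following event.
\begin{itemize}
\item After time $T$, the trajectory $Y^1$ stays in $W$ until some time $t$. It then dies, or jumps out of $B(z,Rr)$ and afterwards avoids $A\cup B_2$.
\item After time $T$ and before leaving $W$, the trajectory $Y^2$ meets $\LE(Y^1[0,t))$.
\end{itemize}
By Lemma~\ref{lem:meet}, Lemma~\ref{lem:escape}(iii) and the compensation formula, this event has conditional probability at least $cs^\alpha\cdot r^{-\alpha}H\ge cH$.

On this event $Y^1$ avoids $A$, and $\LE(Y^1[0,t))\subset B_2$ is never erased. The trajectory $Y^2$ meets this path before hitting $A$ or leaving $B_2$. So the event is contained in the one that defines $D'$, which proves~\eqref{eq:DD}.

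The last claim holds since each state belongs to a bounded number of the balls $B(z,2r)$.
\end{proof}

\subsection{Jumps of the loop-erased walk}
\begin{proposition}\label{prop:jumps}
Let $\gamma^n$ be the loop-erasure of the chain started at $a_n\to a\in\Omega$. Then both statements of Theorem~\ref{thm}(iii) hold for $\gamma^n$.
\end{proposition}

\begin{proof}
By~\eqref{eq:IP}, it is enough to bound the probabilities on the event that $\gamma^n$ stays in a given compact set $K$. Cover $K$ by balls $B(z,r)$ with $cr$-separated centres, so that any two points of $K$ at distance at most $r/2$ lie in a common ball.

We divide $\gamma^n$ into \emph{stages}. If a stage begins at $x\in K$, we choose a ball $B(z,r)\ni x$. The stage lasts until $\gamma^n$ leaves $B_2=B(z,2r)$ or ends. It is \emph{good} if it finishes with the end of $\gamma^n$ or with a jump out of $B(z,Rr)$.

Condition on the part $A$ of $\gamma^n$ up to $x$. The rest is $\LE(Y)$, where $Y$ has the law $\Pi_x$ conditioned to avoid $A$. The stage is good if $Y_\zeta=\dagger$, or if $Y_\zeta\notin B(z,Rr)$ and $Y$ afterwards avoids $A\cup B_2$. By~\eqref{eq:levy} and Lemma~\ref{lem:escape}(ii),(iii), this has conditional probability at least $c$. In the same way, $Y_\zeta=\dagger$ has conditional probability at least $cr^\alpha$. So the expected number of stages is at most $Cr^{-\alpha}$.

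A subpath of diameter greater than $\varepsilon$ with no jump longer than $r$ contains at least $\varepsilon/(5r)-3$ consecutive stages that are not good. The probability of this is at most $Cr^{-\alpha}(1-c)^{\varepsilon/(5r)-3}$, which proves the first statement.

For the second one, cut $\gamma^n$ at a jump $(x,y)$ longer than $\varepsilon$. By (A1), one has $q(x,y)\le C(\varepsilon)\mu(y)k(x)$. By~\eqref{eq:LE} and~\eqref{eq:Z}, the probability that the two parts visit a common ball $B(z,r)$, for some such jump, is at most
\[
C(\varepsilon)\sum\nolimits_y\mu(y)\sum\nolimits_zE_{z,r}(a_n,y)\ \le\ C(\varepsilon)\,r^{\beta/4}.\qedhere
\]
\end{proof}

\section{Convergence of partition functions and of paths}\label{sect:conv}

\subsection{Gluing along long jumps}
Take two admissible approximations of $(\Omega,m)$, with data $(V^j,q^j,k^j,\mu^j)$, $j=1,2$. Tile $\R^d$ by half-open cubes of side $\rho$, and let $\cS$ be a set of cubes contained in $\Omega$. The cubes of $\cS$ have \emph{type} $2$, and all other cubes have type $1$. A state of $V^j$ is \emph{proper} if it lies in a cube of type $j$.

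Given $\eta>0$, we define a chain on $V^1\sqcup V^2$. For $x\in V^i$ and $y\in V^j$, put $k(x):=k^i(x)$, $\mu(y):=\mu^j(y)\mathbf 1\{y\text{ is proper}\}$, and
\[
q(x,y):=\begin{cases}q^i(x,y)&\text{if $i=j$, and $|x-y|<\eta$ or $y$ is proper},\\ \mu(y)J(x,y)&\text{if $i\ne j$ and $|x-y|\ge\eta$},\\ 0&\text{otherwise.}\end{cases}
\]
Between two long jumps, this chain is a massive walk on one of the sets $V^j$. Each long jump lands on a proper state. We call it the \emph{$\cS$-chain}.

\begin{lemma}\label{lem:glue}
Fix $\rho$. If $\eta=\eta_n\to0$ slowly enough, then all $\cS$-chains are admissible. The constants in (A3) can be taken independent of $\rho$ and $\cS$.
\end{lemma}

\begin{proof}
The convergence of $\mu$ and property (A1) are immediate. Let $x\in V^i$, and let $f$ be a Lipschitz function of the position. Then $Lf(x)-L^if(x)$ is the difference of two sums over the cubes of the other type. For fixed $\eta$, both sums converge to the integral of $(f(y)-f(x))J(x,y)\mathbf 1\{|x-y|\ge\eta\}$ over these cubes. The convergence is uniform over $x$ in a compact set and over $f$ of bounded Lipschitz norm. There are finitely many sets $\cS$, so a diagonal choice of $\eta_n$ gives (A2). In particular, \eqref{eq:IP}--\eqref{eq:hitlow} hold for the $\cS$-chains.

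To check (A3) in $B(z,r)$, we use Lemma~\ref{lem:second}. Let $\Lambda$ be a constant that serves in (A3) for both given approximations. Take $s$ much smaller than $r$ and $\rho$. Choose the points $z_j$ so that each ball $B(z_j,2\Lambda s)$ lies inside one cube, and let $T_j$ be the set of proper states in $B(z_j,s)$.

The second assumption of that lemma follows from~\eqref{eq:hit}. By (A1) and~\eqref{eq:dynkin}, a chain in $B(z_j,s/2)$ makes a long jump into $T_j$ before leaving $B(z_j,s)$ with probability at least $c$. So the first assumption follows from~\eqref{eq:hitlow}.

Finally, let the chain start in $T_j$. Inside $B(z_j,\Lambda s)$ it has the same jump and killing rates as one of the two given chains, and the total rates of leaving this ball differ by $o(1)$. By~\eqref{eq:life}, the two can be coupled until the exit time with probability $1-o(1)$. This gives the third assumption.
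\end{proof}

\subsection{Changing the type of one cube}
Fix $y_1,\dots,y_N\in\Omega$ and continuous functions $f_i\ge0$ on $\overline\Omega$ with $\sum_if_i\le1$. For $j=1,2$, fix states $y_i^j\in V^j$ that converge to $y_i$. Let $\Z_\cS$ be the partition function~\eqref{eq:Z} of the $\cS$-chain. Its $i$-th starting state is $y_i^j$, where $j$ is the type of the cube containing $y_i$.

Let $Q\notin\cS$ be a cube with centre $z$. Put $r:=4\sqrt d\,\rho$ and $B:=B(z,r)$, and assume that $B\Subset\Omega$. Let $E_\cS(Q)$ be the sum of the probabilities $E_{z,r}$ for the $\cS$-chain over all pairs of starting states.

\begin{proposition}\label{prop:replace}
As $n\to\infty$, one has $\Z_\cS\le\Z_{\cS\cup\{Q\}}+E_\cS(Q)+o(1)$.
\end{proposition}

\begin{proof}
Let $\Z^*_\cS$ be the probability that the event in~\eqref{eq:labels} occurs and at most one of the $N$ branches visits $B$. Then $\Z_\cS^*\le\Z_\cS\le\Z^*_\cS+E_\cS(Q)$. So it is enough to show that $\Z^*_\cS-\Z^*_{\cS\cup\{Q\}}\to0$.

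\smallskip\noindent\emph{Step 1: $\Z^*$ depends only on the walk outside $B$.} In this step we use the discrete-time jump chain. Identities~\eqref{eq:F} and~\eqref{eq:LE} hold for it, with transition probabilities $\mathsf p$ in place of rates. We add $N$ initial states, regarded as lying outside $B$, from which the chain steps to the $N$ starting states.

Given a trajectory $X$, replace each maximal sojourn in $B$ by one new state $*_{xy}$. Here $x$ is the state before the sojourn, and $y$ is the state or cemetery after it. The result $\widehat X$ is again a Markov chain. Let $\widehat B$ be the set of new states, and define $\widehat\Z{}^*$ from $(\widehat X,\widehat B)$ in the same way as $\Z^*$ from $(X,B)$. We claim that $\Z^*=\widehat\Z{}^*$.

For a set $A$ disjoint from $B$, the factor $F(A)$ is the same for both chains, since it depends only on the numbers of visits to the states of $A$. This settles the configurations in which no branch visits $B$.

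Suppose that exactly one branch visits $B$. Remove its part between the first and the last visit to $B$, inclusive. Let $x$ and $y$ be the neighbours of this part on the branch, and let $A$ be the set of remaining states of all $N$ branches. By~\eqref{eq:F}, the sum over the removed part equals the product of $\mathsf p$ over the remaining steps, times
\[
F(A)\sum\nolimits_{u,v\in B}\mathsf p(x,u)G_A(u,v)\mathsf p(v,y).
\]
The last sum is the total weight of the trajectories from $x$ to $y$ that avoid $A$ in between, begin with a step into $B$, and end with a step out of $B$. This weight is the same for $\widehat X$, which proves the claim.

By Wilson's algorithm, $\widehat\Z{}^*$ is the probability of an event determined by $N$ independent trajectories $\widehat X$. It therefore remains to compare the laws of these trajectories.

\smallskip\noindent\emph{Step 2: the two laws of $\widehat X$ are close in total variation.} The rates $q(x,y)$ and the weights $\mu(y)$ of the two chains differ only if $y\in Q$. Put $B_0:=B(z,r/2)$. By~\eqref{eq:IP}, we may assume that the chains stay in a compact subset of $\Omega$, and that their lifetimes and their numbers of passages from the complement of $B$ to $B_0$ are bounded.

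Outside $B_0$, we run the two chains together. By (A1), both measures $q(x,\cdot)|_Q$ converge weakly to $J(x,y)dy|_Q$, uniformly over such $x$. So the chains can be coupled, up to an event of probability $o(1)$, to enter $B_0$ simultaneously and at positions within $o(1)$ of each other. If the starting states differ, they also lie in $B_0$ within $o(1)$ of each other.

The weights $\mu$ coincide outside $B$. Hence Lemma~\ref{lem:exit} shows that, from such a pair of states, the laws of the first state or cemetery outside $B$ are within $o(1)$ in total variation. We couple them to be equal and repeat. With probability $1-o(1)$, the two trajectories $\widehat X$ coincide.
\end{proof}

\subsection{Convergence of partition functions}
\begin{proposition}\label{prop:Z}
Let $y_1,\dots,y_N\in\Omega$ and $f_1,\dots,f_N\in C(\overline\Omega)$. For every admissible approximation of $(\Omega,m)$ and all states $y_i^n\to y_i$,
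\[
\Z(y_1^n,\dots,y_N^n;f_1,\dots,f_N)\ \to\ \Z^{(m)}_\Omega(y_1,\dots,y_N;f_1,\dots,f_N),
\]
where the limit depends neither on the approximation nor on the choice of $y_i^n$.
\end{proposition}

\begin{proof}
By multilinearity, we may assume that $f_i\ge0$ and $\sum_if_i\le1$. Let $\Z^1$ and $\Z^2$ be the partition functions of two admissible approximations. We show that
\begin{equation}\label{eq:compare}
\limsup\nolimits_{n\to\infty}(\Z^1-\Z^2)\le0 .
\end{equation}
Subsequences of admissible approximations are admissible, so~\eqref{eq:compare} implies both the existence and the uniqueness of the limit.

Let $K\subset\Omega$ be a compact set with the points $y_i$ in its interior. For small $\rho$, let $\cS_K$ be the set of cubes that intersect $K$. The $\emptyset$-chain started in $V^1$ is the first given chain, so $\Z_\emptyset=\Z^1$.

By Lemma~\ref{lem:glue} and Proposition~\ref{prop:two}, for large $n$ and all $\cS\subset\cS_K$,
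\[
\sum\nolimits_{Q\in\cS_K\smallsetminus\cS}E_\cS(Q)\le CN^2\rho^{\beta/4},
\]
where $C$ and $\beta$ do not depend on $\rho$. Starting from $\cS=\emptyset$, we add the cubes one at a time, always choosing a cube with the least $E_\cS(Q)$. When $l$ cubes remain, this least value is at most $CN^2\rho^{\beta/4}/l$. For fixed $\rho$ there are finitely many pairs $(\cS,Q)$, so the errors in Proposition~\ref{prop:replace} are uniform. Summing over $l\le C\rho^{-d}$, we get
\[
\Z^1\le\Z_{\cS_K}+CN^2\rho^{\beta/4}\log(1/\rho)+o(1).
\]

The $\cS_K$-chain and the second given chain have the same jump and killing rates within $K$. They can thus be coupled until one of them visits a state outside $K$. By~\eqref{eq:IP} and Wilson's algorithm,
\[
\limsup_{n\to\infty}|\Z_{\cS_K}-\Z^2|\le2\sum\nolimits_i\P_{y_i}[\,\xi\text{ visits }\Omega\smallsetminus\mathrm{Int}\,K\,].
\]
Letting $\rho\to0$ and then $K\uparrow\Omega$, we obtain~\eqref{eq:compare}.
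\end{proof}

Since the states $y_i^n\to y_i$ are arbitrary, the convergence is locally uniform in $y_1,\dots,y_N$ and the limit is continuous. Also, $|\Z|\le\prod_i\|f_i\|_\infty$, so the convergence is uniform over compact families of functions $f_i$.

\subsection{Proof of Theorem~\ref{thm}}
We prove (i) for an arbitrary admissible approximation. Let $\gamma^n$ be the loop-erasure of the chain started at $a_n\to a$, and fix $\varepsilon>0$. Let $e_1,\dots,e_\nu$ be the jumps of $\gamma^n$ longer than $\varepsilon$, in chronological order, and put
\[
\Sigma_\varepsilon^n:=(e_1,\dots,e_\nu;\gamma^n_\End).
\]
These jumps are among the jumps of the chain. So, by~\eqref{eq:IP}, the lists $\Sigma^n_\varepsilon$ are tight. In each subsequential limit $\Sigma_\varepsilon$, all points lie in $\Omega$ and all jumps are strictly longer than $\varepsilon$. Moreover, $\nu$ is dominated by the number of such jumps of $\xi$, which has a geometric tail since $\inf_\Omega\kappa>0$.

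Let $f\in C_c(\Omega)$, and let $g_1,\dots,g_l$ be continuous functions with compact support in $\{(x,y)\in\Omega^2:|x-y|>\varepsilon\}$. Cutting $\gamma^n$ at $l$ of its jumps and using~\eqref{eq:LE} and~\eqref{eq:Z}, we get
\begin{equation}\label{eq:moments}
\E\Bigl[f(\gamma^n_\End)\sum_{j_1<\dots<j_l}\prod_{i=1}^lg_i(e_{j_i})\Bigr]=\sum_{y_1,\dots,y_l}\Z(a_n,y_1,\dots,y_l;f_1,\dots,f_l,f),
\end{equation}
where, by (A1),
\[
f_i(x):=\frac{g_i(x,y_i)q(x,y_i)}{k(x)}=(1+o(1))\,\mu(y_i)\,\frac{g_i(x,y_i)J(x,y_i)}{\kappa(x)} .
\]
By Proposition~\ref{prop:Z}, the right-hand side of~\eqref{eq:moments} converges to
\begin{equation}\label{eq:limit}
\int_{\Omega^l}\Z^{(m)}_\Omega\Bigl(a,y_1,\dots,y_l;\frac{(g_1J)(\cdot,y_1)}{\kappa},\dots,\frac{(g_lJ)(\cdot,y_l)}{\kappa},f\Bigr)\,dy_1\cdots dy_l .
\end{equation}
On a compact subset of $\Omega$, the rate of jumps longer than $\varepsilon$ is bounded from above and the killing rate is bounded from below. So the variables on the left-hand side of~\eqref{eq:moments} are uniformly integrable. Hence~\eqref{eq:limit} determines, for each $l\geq0$, the expected counting measure $\mathfrak M_l$ of the sublists $(e_{j_1},\dots,e_{j_l};\gamma_\End)$ of $\Sigma_\varepsilon$.

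These measures determine the law of $\Sigma_\varepsilon$. Indeed, for a bounded function $\Phi$ consider
\[
\psi(s):=\E\Bigl[(1-s)^{\nu-l}\sum\nolimits_{j_1<\dots<j_l}\Phi(e_{j_1},\dots,e_{j_l};\gamma_\End)\Bigr].
\]
Since $\nu$ has a geometric tail, $\psi$ is analytic in a disc $|1-s|<1+c$. Its Taylor coefficients at $s=0$ are integrals against $\mathfrak M_l,\mathfrak M_{l+1},\dots$, while $\psi(1)=\E[\Phi(\Sigma_\varepsilon);\nu=l]$. Thus $\Sigma^n_\varepsilon$ converges in law, and the limit does not depend on the approximation.

Consider the sequence made of $a_n$, the endpoints of $e_1,\dots,e_\nu$, and $\gamma^n_\End$. Its distance from $\gamma^n$ is at most the largest diameter of a subpath of $\gamma^n$ with no jump longer than $\varepsilon$. By Proposition~\ref{prop:jumps}, this distance tends to zero in probability as $n\to\infty$ and then $\varepsilon\to0$. So the laws of $\gamma^n$ form a Cauchy sequence in the Prokhorov metric. The space of paths is complete and separable, hence these laws converge, and the limit does not depend on the approximation. Together with Lemma~\ref{lem:lattice}, this proves (i).

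For (ii), apply this result to the approximation of $(\varphi(\Omega),m')$ given by Lemma~\ref{lem:mobius}. Its loop-erasure converges to $\P^{(m')}_{(\varphi(\Omega);\varphi(a))}$. It is also the image of $\gamma^\delta$ weighted by $w^\delta(\gamma^\delta_\End)$. Both limiting endpoints lie inside their domains almost surely, so we may test against functions that vanish unless the endpoint is in a compact set. Since $w^\delta\to w$ locally uniformly, (ii) follows.

Part (iii) is Proposition~\ref{prop:jumps}.

For (iv), note that the conditioning weights the law of $\gamma^\delta$ by a constant multiple of $(1-m/k)(\gamma^\delta_\End)$. This weight is bounded and converges locally uniformly, so the conditioned laws converge by (i). As in~\cite[Section~2.6]{CW}, both bounds of Lemma~\ref{lem:density} pass to the limit. The first one does so by the portmanteau theorem, and gives the bound on the density. The second one does so by the lower semicontinuity of relative entropy, and gives absolute continuity in the opposite direction. \qed

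\begin{remark}
Formula~\eqref{eq:limit} describes the limit: the joint intensity of $l$ successive jumps is $\prod_iJ(x_i,y_i)$ times the partition function of $l+1$ mutually avoiding paths. We do not know a closed formula for $\Z^{(m)}_\Omega$ when $N\ge2$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BL} R.~F. Bass and D.~A. Levin, \emph{Transition probabilities for symmetric jump processes}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem{BBK} M.~Bauer, D.~Bernard and K.~Kyt\"ol\"a, \emph{LERW as an example of off-critical SLEs}, J. Stat. Phys. 132 (2008).

\bibitem{BGR} R.~M. Blumenthal, R.~K. Getoor and D.~B. Ray, \emph{On the distribution of first hits for the symmetric stable processes}, Trans. Amer. Math. Soc. 99 (1961).

\bibitem{Bogdan} K.~Bogdan, \emph{The boundary Harnack principle for the fractional Laplacian}, Studia Math. 123 (1997).

\bibitem{BKK} K.~Bogdan, T.~Kulczycki and M.~Kwa\'snicki, \emph{Estimates and structure of $\alpha$-harmonic functions}, Probab. Theory Related Fields 140 (2008).

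\bibitem{BZ} K.~Bogdan and T.~\.Zak, \emph{On Kelvin transformation}, J. Theoret. Probab. 19 (2006).

\bibitem{Cai} G.~Cai, \emph{The Brownian loop-catcher}, arXiv:2607.18070.

\bibitem{CLS} G.~Cai, X.~Li and D.~Shiraishi, \emph{Characterization and scaling limit of three-dimensional loop-erased random walk and random-walk loop-catchers}, arXiv:2610.12047.

\bibitem{Cao} S.~Cao, \emph{Scaling limits of loop-erased Markov chains on resistance spaces via a partial loop-erasing approach}, Adv. Math. (2023).

\bibitem{CW} D.~Chelkak and Y.~Wan, \emph{On the convergence of massive loop-erased random walks to massive SLE(2) curves}, Electron. J. Probab. 26 (2021); arXiv:1903.08045.

\bibitem{EK} S.~N. Ethier and T.~G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.

\bibitem{IW} N.~Ikeda and S.~Watanabe, \emph{On some relations between the harmonic measure and the L\'evy measure for a certain class of Markov processes}, J. Math. Kyoto Univ. 2 (1962).

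\bibitem{Kozma} G.~Kozma, \emph{The scaling limit of loop-erased random walk in three dimensions}, Acta Math. 199 (2007).

\bibitem{Lawler} G.~F. Lawler, \emph{Topics in loop measures and the loop-erased walk}, Probab. Surv. 15 (2018).

\bibitem{LSW} G.~F. Lawler, O.~Schramm and W.~Werner, \emph{Conformal invariance of planar loop-erased random walks and uniform spanning trees}, Ann. Probab. 32 (2004).

\bibitem{LS} X.~Li and D.~Shiraishi, \emph{Convergence of three-dimensional loop-erased random walk in the natural parametrization}, arXiv:1811.11685.

\bibitem{LPS} R.~Lyons, Y.~Peres and O.~Schramm, \emph{Markov chain intersections and the loop-erased walk}, Ann. Inst. H. Poincar\'e Probab. Statist. 39 (2003).

\bibitem{MS} N.~Makarov and S.~Smirnov, \emph{Off-critical lattice models and massive SLEs}, XVIth International Congress on Mathematical Physics, World Scientific, 2010; arXiv:0909.5377.

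\bibitem{SS} A.~Sapozhnikov and D.~Shiraishi, \emph{On Brownian motion, simple paths, and loops}, Probab. Theory Related Fields 172 (2018).

\bibitem{Taylor} S.~J. Taylor, \emph{Multiple points for the sample paths of the symmetric stable process}, Z. Wahrsch. Verw. Gebiete 5 (1966).

\bibitem{Wilson} D.~B. Wilson, \emph{Generating random spanning trees more quickly than the cover time}, Proc. 28th ACM Symposium on Theory of Computing, 1996.

\bibitem{XPFD} T.~Xiao, X.~Pan, Z.~Fan and Y.~Deng, \emph{Scaling of long-range loop-erased random walks}, arXiv:2603.27992.

\bibitem{YY} A.~Yadin and A.~Yehudayoff, \emph{Loop-erased random walk and Poisson kernel on planar graphs}, Ann. Probab. 39 (2011).

\end{thebibliography}

\end{document}
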